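# Smooth Fano varieties without free rational curves in every positive characteristic, and their fundamental group schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every prime $p$ and every $n\ge 3p-2$ we construct a smooth Fano $n$-fold of characteristic $p$ with no free rational curve. This answers Kollár's question on the separable rational connectedness of Fano varieties negatively in every positive characteristic. We also prove that every finite connected group scheme is the Nori fundamental group scheme of a smooth Fano variety of Picard number one.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$. A *Fano variety* is a smooth connected projective variety $X$ with $-K_X$ ample. A nonconstant map $f:\mathbf P^1\to X$ is *free* if $f^*T_X$ is globally generated. Free curves exist if and only if $X$ is separably uniruled [Ko96, IV.1.9]. We write $\pi_1^N(X)$ for Nori's fundamental group scheme, the Tannaka group of the essentially finite bundles on $X$ [No].

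In characteristic zero, Fano varieties are rationally connected and simply connected [Ca, KMM]. Kollár asked whether Fano varieties in characteristic $p$ are separably rationally connected [Ko96, IV.1.10.1].

### Previous results

- General Fano hypersurfaces and complete intersections are separably rationally connected, by Zhu [Zh] and Chen–Zhu [CZ].
- Waldron and Witaszek [WW] recently gave the first counterexample to Kollár's question. It is a Fano fourfold in characteristic $2$ with no free rational curve and with $H^1(X,\mathcal O_X)\cong k$. I know of no earlier Fano variety in odd characteristic that fails to be separably rationally connected or has $H^1(X,\mathcal O_X)\neq0$.
- Antei and Biswas [AB] proved that $\pi_1^N$ of a Fano variety is finite. It is trivial in the globally $F$-regular case, by Krah and Vial [KV]. For the fourfold of [WW] it has $\alpha_2$ as a quotient.
- Bassan [Ba] realized every finite group scheme as $\pi_1^N$ of a smooth projective variety, with no Fano condition.

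### New results

**Theorem A.** *For every prime $p$ and every $n\ge 3p-2$ there is a Fano $n$-fold $X$ over $k$, of Picard number one, such that:*

1. *$X$ has no free rational curve, so it is neither separably uniruled nor separably rationally connected;*
2. *$H^1(X,\mathcal O_X)\ne0$;*
3. *$\operatorname{Pic}X$ contains $(\mathbf Z/p)^{n+1}$.*

**Theorem B.** *Let $G$ be a finite connected group scheme over $k$, not necessarily commutative. For every sufficiently large $n$ there is a Fano $n$-fold $X$ over $k$ with no free rational curve such that*
$$\pi_1^N(X)\cong G,\qquad \operatorname{Pic}X\cong \mathbf Z\oplus\operatorname{Hom}(G,\mathbf G_m),\qquad H^1(X,\mathcal O_X)\cong\operatorname{Hom}(G,\mathbf G_a).$$

Together with [AB], Theorem B shows that the fundamental group schemes of étale simply connected Fano varieties are *exactly* the finite connected group schemes. We do not address whether a Fano variety can have a nontrivial étale cover.

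Taking $G$ diagonalizable, every finite abelian $p$-group is the torsion subgroup of the Picard group of a Fano variety. If $D$ is a nontrivial torsion divisor, then $D$ is nef and $D-K_X$ is ample, but $|mD|$ is empty for infinitely many $m$. So the conclusion "$|mD|$ is free for all $m\gg0$" of the base point free theorem fails for smooth varieties in every positive characteristic. Tanaka [Ta] had shown that its relative form fails for klt threefolds in characteristics $2$ and $3$.

### Method and credit

The starting point is the mechanism behind Maccan's non-reduced automorphism groups [Mac, §4.3]. A Frobenius kernel acts trivially on Frobenius-twisted data, so it can act where the full group cannot. We use this twice. First, $y\mapsto y+\tau\phi(y^q)$ defines an action of $\alpha_q$ for any polynomial map $\phi$. Second, $q$-th powers supply invariant equations whose degree is independent of the number of variables.

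We then run a Godeaux–Serre construction. In its usual form this cannot give Fano varieties: a Fano complete intersection has $\chi(\mathcal O)=1$, which excludes free actions. We avoid the obstruction by giving $\tau$ negative degree. For $q=2$ this is a quotient by a negative foliation, as in Maddock [Mad] and [WW]. The vector field in Section 3 is the one used in [WW] for $p=2$. Excluding free curves by positive subsheaves of differential forms is due to Kollár [Ko95].

The new ingredients are a quotient theorem with a degree bound independent of the dimension, a space of infinitesimal paths in $G$, and two vanishing lemmas that compute $\pi_1^N$ exactly.

## 2. Fano quotients

Fix $q=p^m>1$ and put $H=\alpha_q$. The letters $\tau,\sigma$ denote coordinates on $H$, so $\tau^q=\sigma^q=0$. We write an $H$-action on an algebra or vector space as
$$\tau\cdot f=\sum_{l<q}\tau^lD_lf .$$
Every $D_{q-1}f$ is invariant. In an algebra, so is every $q$-th power.

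An action on a graded algebra $R$ has *weight* $w\geq1$ if $D_l$ raises degrees by $lw$. We then set $\deg\tau=\deg\sigma=-w$. The action and the grading combine to an action of $\Gamma=H\rtimes\mathbf G_m$ on $\operatorname{Spec}R$.

A *cocycle* over $R$ is a matrix $c(\tau)\in \mathrm{GL}_r(R[\tau])$, with entries of degree $0$, such that
$$c(0)=1,\qquad c(\tau+\sigma)=(\tau\cdot c(\sigma))\,c(\tau).$$
A morphism $c\to c'$ is a matrix $A$ over $k$ with $Ac=c'A$. Cocycles form a tensor category $\mathcal C(R)$, with a forgetful functor to vector spaces.

**Proposition 1.** *Let $R=k[\xi_1,\dots,\xi_s]$, with $\deg\xi_i=d_i>0$, carry an $H$-action of weight $w$. Let $B\subset\operatorname{Spec}R$ be a closed $\mathbf G_m$-stable subset of dimension at most $b$, where $b\geq1$. Assume that at each point outside $B$:*

- *(i) some variable of degree $1$ is nonzero;*
- *(ii) the vector fields $D_1$ and $\sum d_i\xi_i\,\partial/\partial\xi_i$ are linearly independent.*

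*Let $e$ be a positive common multiple of $w,d_1,\dots,d_s$, and put $\delta=2qe$. Assume that*
$$n:=s-1-b\ge3,\qquad \iota:=\sum d_i-b\delta-(q-1)w>0 .$$
*Then there is a Fano $n$-fold $X$ of Picard number one such that:*

- *(a) $X$ has no free rational curve;*
- *(b) $\operatorname{Rep}\pi_1^N(X)\simeq\mathcal C(R)$, compatibly with tensor products and forgetful functors;*
- *(c) $\operatorname{Pic}X\cong\mathbf Z\oplus\operatorname{Hom}(\pi_1^N(X),\mathbf G_m)$ and $H^1(X,\mathcal O_X)\cong\operatorname{Hom}(\pi_1^N(X),\mathbf G_a)$.*

**Proof.** *Step 1: the ambient quotient.* The open set $V=\operatorname{Spec}R\setminus B$ is $\Gamma$-stable because $H$ is infinitesimal. By (i) and (ii), stabilizers have no nontrivial $k$-points and have zero Lie algebra, so they are trivial. By (i), $U=V/\mathbf G_m$ is a smooth open subset of $\operatorname{Proj}R$, with Euler sequence
$$0\to\Omega_U\to\bigoplus\mathcal O_U(-d_i)\to\mathcal O_U\to0. \tag{1}$$
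Let $Z$ be the image of $U$ under the finite homeomorphism $\pi:\operatorname{Proj}R\to\operatorname{Proj}R^H$.

The map $V\to V/H$ is an $H$-torsor, and $\mathbf G_m$ acts on $V/H$ with trivial stabilizers. So the degrees of the homogeneous invariants that are nonzero at a given point of $V$ generate $\mathbf Z$. Hence, locally on $Z$, there is an invariant unit $g$ of degree $1$. It follows that $V\to Z$ is a $\Gamma$-torsor, that $L=\mathcal O_Z(1)$ is invertible, and that $\pi^*L=\mathcal O_U(1)$.

An $\alpha_q$-torsor over an affine scheme is obtained by adjoining a $q$-th root $\theta$ with $\tau\cdot\theta=\theta+\tau$. Here we may take $\theta$ homogeneous of degree $-w$. With $t=g^w\theta$ we get, locally,
$$\mathcal O_U=\mathcal O_Z[t]/(t^q-h),\qquad \tau\cdot t=t+\tau g^w. \tag{2}$$
Since $U$ is smooth and faithfully flat over $Z$, the variety $Z$ is smooth. By the Jacobian criterion, $dh$ has no zeros.

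Other choices have the form $g'=\epsilon g$ and $t'=\epsilon^w(t+\epsilon')$, with $\epsilon\in\mathcal O_Z^*$ and $\epsilon'\in\mathcal O_Z$. Then $dh'=\epsilon^{qw}dh$. So $g^{qw}\mapsto dh$ defines a global, nowhere vanishing map
$$\beta:L^{qw}\to\Omega_Z .$$
In the same way $g^w\mapsto dt$ identifies $\pi^*L^w$ with $\Omega_{U/Z}$. The exact sequence
$$0\to\pi^*L^{qw}\to\pi^*\Omega_Z\to\Omega_U\to\pi^*L^w\to0$$
and (1) give
$$\pi^*\omega_Z\cong\mathcal O_U\Big((q-1)w-\sum d_i\Big). \tag{3}$$

*Step 2: invariants of degree $\delta$.* The space $\Lambda=R^H_\delta$ contains the $q$-th powers $\xi_i^{\delta/d_i}$, so it has no base points on $\operatorname{Proj}R$. We claim that it surjects onto $L^\delta\otimes\mathcal O_Z/\mathfrak m_z^2$ for each $z\in Z(k)$.

Let $u\in U$ lie over $z$, and trivialize $L$ by $g$. Subtract a constant from $t$ so that $t(u)=0$. Choose regular parameters $h,v_1,v_2,\dots$ at $z$. Then $t,v_1,v_2,\dots$ are regular parameters at $u$.

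If $\xi$ is a variable of degree $1$ with $\xi(u)\neq0$, the other ratios $\xi_i/\xi^{d_i}$ are affine coordinates near $u$. So $R_d$ surjects onto $\mathcal O_U/\mathfrak m_u^{a+1}$ whenever $d\ge ae$. In particular $R_{\delta-(q-1)w}$ surjects onto $\mathcal O_U/\mathfrak m_u^{q+1}$.

By (2), $D_{q-1}$ becomes the surjective $\mathcal O_Z$-linear map $\mathcal O_U\to\mathcal O_Z$ that takes the coefficient of $t^{q-1}$. It sends $\mathfrak m_u^{q+1}$ into $(h)+\mathfrak m_z^2$, because
$$\mathfrak m_u^{q+1}\subset(t^q)+(v_1,v_2,\dots)^2 .$$
Thus $D_{q-1}R_{\delta-(q-1)w}\subset\Lambda$ surjects onto $\mathcal O_Z/((h)+\mathfrak m_z^2)$.

Finally choose $f\in R_{2e}$ with $f\equiv t \bmod\mathfrak m_u^2$. Then $f^q\in\Lambda$ and $f^q\equiv h\bmod\mathfrak m_z^2$. This proves the claim.

*Step 3: the variety.* Take general $f_1,\dots,f_b\in\Lambda$. They form a regular sequence. Their zero scheme $W\subset\operatorname{Proj}R$ lies in $U$, since the complement of $U$ has dimension less than $b$. Let $X\subset Z$ be their zero scheme, so that $W=\pi^{-1}X$ and $X$ is projective.

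We have $\dim Z=n+b$. By Step 2, the vanishing of all $f_i$ at a given $z$ has codimension $b$ in $\Lambda^b$. Linear dependence of $df_1,\dots,df_b$ at $z$ has further codimension $n+1$. Their linear dependence modulo $dh$ has further codimension $n$. Hence $X$ is smooth of dimension $n$, and the induced map $\beta_X:L^{qw}|_X\to\Omega_X$ has finitely many zeros. By (2), the smooth locus $W^0$ of $W$ has finite complement.

The ring $\bar R=R/(f_1,\dots,f_b)$ is a complete intersection of dimension $n+1$. The punctured cones over $W$ and $W^0$ have complements of codimension at least $3$ in $\operatorname{Spec}\bar R$. So on both $W$ and $W^0$,
$$H^0(\mathcal O(j))=\bar R_j,\qquad H^1(\mathcal O(j))=0\qquad(j\in\mathbf Z). \tag{4}$$
In particular $X$ is connected. By (3) and adjunction, $\pi^*\omega_X\cong\mathcal O_W(-\iota)$. Since $\pi$ is finite and surjective, $X$ is Fano and $L|_X$ is ample.

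For any nonconstant $f:\mathbf P^1\to X$, the dual of $\beta_X$ gives a nonzero map $f^*T_X\to f^*L^{-qw}$. The target has negative degree, so $f$ is not free. This proves (a).

*Step 4: bundles on $W$.* A complete intersection local ring of dimension at least $4$ is pure and parafactorial [SGA2, X.3.4 and XI.3.13]. That is, finite étale covers and line bundles on its punctured spectrum extend over the closed point. We apply this at the vertex of $\operatorname{Spec}\bar R$.

For a line bundle $E$ on $W$, the graded module $\bigoplus_jH^0(E(j))$ is then free. So $\operatorname{Pic}W=\mathbf Z\cdot\mathcal O(1)$.

For an étale cover $W'\to W$ of degree $r$, the fibre of $\bigoplus_j H^0(W',\mathcal O(j))$ at the vertex is a graded étale algebra of dimension $r$. It must lie in degree $0$. So $h^0(\mathcal O_{W'})\geq r$ and the cover is trivial.

Next, the conormal sequence
$$0\to\mathcal O_{W^0}(-\delta)^{b}\to\Omega_U|_{W^0}\to\Omega_{W^0}\to0,$$
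together with (1) and (4), gives $H^0(W^0,\Omega_{W^0})=0$. Let $F$ denote Frobenius, and let $E$ be a bundle on $W$ with $F^*E$ trivial. The canonical connection on $F^*E|_{W^0}$ is given by a matrix of global $1$-forms, so it is the trivial connection. By Cartier descent [Ka, 5.1], $E|_{W^0}$ is trivial. Since $W$ is normal, $E$ is trivial.

*Step 5: bundles on $X$.* A bundle $E$ on $X$ is essentially finite if and only if $\pi^*E$ is trivial. Indeed, if $E$ is essentially finite, some Frobenius pullback of $E$ is trivialized by a finite étale cover, so $\pi^*E$ is trivial by Step 4. Conversely, $F_X^m$ factors through $\pi$. So if $\pi^*E$ is trivial then $F^{m*}E$ is trivial, and $E$ comes from a torsor under a Frobenius kernel of $\mathrm{GL}_r$.

The punctured cone $C=\operatorname{Spec}\bar R\setminus\{0\}$ is a $\Gamma$-torsor over $X$, and $W=C/\mathbf G_m$. By descent, a bundle on $X$ with a trivialization on $W$ is an $H$-linearization of $\mathcal O_C^r$ compatible with the trivial $\mathbf G_m$-linearization. By (4), this is a cocycle over $\bar R$, and morphisms are matrices over $\bar R_0=k$.

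The cocycle identities involve only degrees at most $2(q-1)w<\delta$, where $R$ and $\bar R$ agree. The forgetful functor is $E\mapsto H^0(W,\pi^*E)$, which is isomorphic to the fibre functor at any $k$-point. This proves (b).

The map $\pi^*:\operatorname{Pic}X\to\operatorname{Pic}W=\mathbf Z$ is split by $L$. Its kernel consists of the essentially finite line bundles and is killed by $q$. So $X$ has Picard number one. By (4), every extension of $\mathcal O_X$ by $\mathcal O_X$ is trivial on $W$, hence essentially finite. This proves (c). ∎

## 3. Proof of Theorem A

Take $q=p$ and $R=k[x_0,\dots,x_{n+1}]$ with the standard grading. Define an action of weight $1$ by
$$\tau\cdot x_0=x_0,\qquad \tau\cdot x_i=\frac{x_i}{1-\tau x_i}\quad(i\ge1).$$
Then $D_1=\sum_{i\ge1}x_i^2\,\partial/\partial x_i$. At a point $x\ne0$, condition (ii) fails exactly when there is a scalar $\lambda$ with $\lambda x_0=0$ and $x_i^2=\lambda x_i$ for all $i\ge1$. These points lie on finitely many lines through the origin. Let $B$ be their union.

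We may take $b=e=1$ and $\delta=2p$. Then
$$\iota=(n+2)-2p-(p-1)=n-3p+3>0 .$$
Proposition 1 gives a Fano $n$-fold $X$ of Picard number one with no free rational curve.

The cocycle $\left(\begin{smallmatrix}1&\tau x_0\\0&1\end{smallmatrix}\right)$ is a nonsplit self-extension of the trivial cocycle, so $H^1(X,\mathcal O_X)\neq0$. For $i\ge1$, the element $1-\tau x_i$ is a cocycle of rank one and order $p$. Their coefficients of $\tau$ are linearly independent, so they generate $(\mathbf Z/p)^{n+1}\subset\operatorname{Pic}X$. ∎

## 4. Paths in a finite connected group scheme

Let $G$ be finite and connected. By [Wa, 14.4] there is a presentation
$$\mathcal O(G)=k[x_1,\dots,x_d]/(x_1^{q_1},\dots,x_d^{q_d}),\qquad q_j=p^{m_j}>1. \tag{5}$$
Fix $q=p^m>1$ with $q\ge q_j$ for all $j$. Put $r_j=q/q_j$ and $w=q-1$.

The ideal $I_i=\{f:f^{p^i}=0\}$ is a Hopf ideal, because $k$ is perfect. Let $G_i$ be the subgroup it defines, and put
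$$A_i=\mathcal O(G_i\backslash G)=\{f:\Delta f-1\otimes f\in I_i\otimes\mathcal O(G)\}.$$
The algebra $A_i$ is stable under right translations and has dimension $|G|/|G_i|$. Its augmentation ideal $A_i^+$ generates $I_i$. The displayed formula shows that $A_i\subset A_{i+1}$ and $A_{i+1}^p\subset A_i$.

**Lemma 2.** *The presentation (5) can be chosen so that each $A_i$ is generated as an algebra by the elements $x_j^{p^{\max(m_j-i,0)}}$.*

**Proof.** Let $\mathfrak m$ be the maximal ideal of $\mathcal O(G)$. In any presentation, $x_j\in I_{m_j}\subset A_{m_j}^++\mathfrak m^2$. Replace $x_j$ by an element of $A_{m_j}^+$ congruent to it modulo $\mathfrak m^2$. The new elements generate $\mathcal O(G)$ and satisfy $x_j^{q_j}=0$. By counting dimensions, they again give a presentation (5).

The listed powers lie in $A_i$, by the two inclusions above. They generate a subalgebra of dimension $\prod_j p^{\min(m_j,i)}$. By (5) they also generate the ideal $I_i$, so this number equals $|G|/|G_i|$. ∎

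Fix such coordinates. A *path* over a $k$-algebra $K$ is a morphism of $K$-schemes $\gamma:H_K\to G_K$ of the form
$$\gamma^*x_j=\gamma_j(\sigma)=\sum_{0\le l<q,\ r_j\mid l}a_{j,l}\,\sigma^l .$$
Since $\gamma_j(\sigma)^{q_j}=a_{j,0}^{q_j}$, paths are parametrized by the spectrum of
$$S=S(q_1,\dots,q_d)=k[a_{j,l}]/(a_{1,0}^{q_1},\dots,a_{d,0}^{q_d}).$$
Put $\deg a_{j,l}=lw$. Translation, $\gamma(\sigma)\mapsto\gamma(\sigma+\tau)$, is an $H$-action of weight $w$. Evaluation at $0$ identifies $S_0$ with $\mathcal O(G)$.

By Lemma 2, a morphism $\gamma:H_K\to G_K$ is a path if and only if $\gamma^*A_i\subset K[\sigma^{q/p^i}]$ for $0\le i\le m$. This condition is preserved by right translation by $G(K)$. So $G$ acts on $\operatorname{Spec}S$, commuting with $\Gamma$.

The map $\gamma\mapsto(\gamma\cdot\gamma(0)^{-1},\gamma(0))$ identifies $\operatorname{Spec}S$ with $\{\gamma(0)=1\}\times G$. Therefore
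$$S^G\cong k[a_{j,l}:l>0]$$
is a positively graded *polynomial* ring in $\nu=\sum(q_j-1)$ variables, with an $H$-action of weight $w$.

To make the quotient Fano we add many variables. For $N\ge2$ let
$$Y=k[y_1,\dots,y_N,z],\qquad \deg y_i=1,\quad \deg z=q .$$
Put $\phi=(y_2^q,\dots,y_N^q,z)$ and define
$$\tau\cdot y_i=y_i+\tau\phi_i,\qquad \tau\cdot z=z .$$
The $\phi_i$ are fixed by this substitution, so it is an $H$-action of weight $w$. We will show that $\mathcal C(S^G\otimes Y)\simeq\operatorname{Rep}G$.

## 5. Two vanishing lemmas

An *additive cocycle* in an $H$-module $M$ is an element $c=\sum_{0<l<q}\tau^lc_l$ of $M[\tau]$ with
$$c(\tau+\sigma)=c(\tau)+\tau\cdot c(\sigma).$$
Equivalently, $D_lc_i=\binom{i+l}{i}c_{i+l}$ for $0<i,l<q$, where $c_l=0$ for $l\geq q$. It is a *coboundary* if it equals $\tau\cdot f-f$ for some $f\in M$.

**Lemma 3.** *The $H$-invariant elements of $S_0$ are the constants. Every additive cocycle of degree $0$ in $S$ is the coboundary of an element of $S_0$.*

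**Proof.** The statement depends only on $q$ and $(q_1,\dots,q_d)$. We fix $q$ and induct on $\sum q_j$. The case $d=0$ is clear.

The module $\Omega_S$ is free on the $da_{j,l}$. So $\Omega_S=\bigoplus_jS\otimes V_j$, where $V_j$ is the $H$-module spanned by the $da_{j,l}$.

Let $\varepsilon:V_j\to k$ take the coefficient of $da_{j,q-r_j}$. The map $v\mapsto\varepsilon(\tau\cdot v)$ sends $da_{j,l}$ to $\binom{q-r_j}{l}\tau^{q-r_j-l}$. By Lucas' theorem it is an isomorphism of $V_j$ onto $\mathcal O(H/\alpha_{r_j})$. The tensor identity and Shapiro's lemma [Ja, I.3.6 and I.4.6] therefore give isomorphisms
$$H^i(H,M\otimes V_j)\cong H^i(\alpha_{r_j},M)$$
which lower degrees by $(q-r_j)w$.

Suppose $M$ is graded in degrees $\ge0$. Then the $0$-cochains and $1$-cochains of $\alpha_{r_j}$ in $M$ have degrees at least $-(r_j-1)w$. Since $q-r_j\ge r_j$, we obtain
$$H^0(H,M\otimes V_j)_0=H^1(H,M\otimes V_j)_0=0. \tag{6}$$

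Let $c$ be an additive cocycle of degree $0$ in $S$. By (6),
$$dc=\tau\cdot\omega-\omega,\qquad\text{where }\omega=\sum_j\omega_j\,da_{j,0},\quad \omega_j\in S_0. \tag{7}$$
Then $d\omega$ is an invariant of degree $0$ in $\Omega_S^2\subset\bigoplus_j\Omega_S\otimes V_j$. So $d\omega=0$ by (6).

Write $\partial_j=\partial/\partial a_{j,0}$ and $u=q/p$. We claim that $\partial_j^{p-1}\omega_j=0$. Comparing coefficients of $\tau^u\,da_{j,u}$ in (7) gives $\partial c_u/\partial a_{j,u}=\omega_j$. Set all variables of positive degree other than $a_{j,u}$ equal to zero. This gives an $H$-equivariant quotient $S_0[a_{j,u}]$ of $S$. In this quotient $c_u=\omega_ja_{j,u}$ and $D_u=a_{j,u}\partial_j$. The cocycle identity gives $D_u^{p-1}c_u=0$, which proves the claim.

By the Künneth formula, every closed $1$-form on the truncated polynomial ring $S_0$ has the form
$$df+\sum_j h_j\,a_{j,0}^{p-1}\,da_{j,0},\qquad h_j\in k[a_{1,0}^p,\dots,a_{d,0}^p].$$
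For our form $\omega$ we get $h_j=-\partial_j^{p-1}\omega_j=0$. Thus $\omega=df$. After subtracting the coboundary of $f$ from $c$, we may assume $dc=0$.

The $c_l$ are now polynomials in the $p$-th powers of the variables, and they have degree less than $qw$. So they lie in
$$S'=k[a_{j,l}^p:pl<q]\subset S.$$
The generators of $S'$ are the coefficients of the $\gamma_j(\sigma)^p$. Hence $S'$ is isomorphic, as a graded $H$-algebra, to $S(q_1/p,\dots,q_d/p)$, with entries equal to $1$ omitted. By induction $c$ is a coboundary.

Finally, if $f\in S_0$ is invariant, then $df=0$ by (6). So $f\in S'$, and $f$ is constant by induction. ∎

**Lemma 4.** *Let $Y^+$ be the positive degree part of $Y$, and let $j\geq0$. Every additive cocycle $c$ of degree $-jw$ in $Y^+$ is zero.*

**Proof.** Since $c_l\in Y^+$ has degree $(l-j)w$, the cocycle $c$ is divisible by $\tau^{j+1}$. The reductions below preserve this property.

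Let $T_N=k[v,\Phi_1,\dots,\Phi_N,y_1,\dots,y_N]$ be a polynomial ring, with $\deg v=\deg\Phi_i=q$ and $\deg y_i=1$. Let $H$ fix $v$ and $\Phi$, and act by $y\mapsto y+\tau\Phi$.

The ring $Y$ is free over the polynomial ring $k[y_1^q,\phi_1,\dots,\phi_N]$, on the monomials in $y$ with exponents less than $q$. Writing $v$ for $y_1^q$ and $\Phi_i$ for $\phi_i$ therefore embeds $Y$ in $T_N$ as a graded $H$-module.

For vectors $\mathbf a,\mathbf b\in k^N$, the substitution
$$y\mapsto y_1\mathbf a+y_2\mathbf b,\qquad \Phi\mapsto\Phi_1\mathbf a+\Phi_2\mathbf b$$
is a graded equivariant map $T_N\to T_2$. Any two vectors lie in a plane, so these maps are jointly injective. We may thus assume that $c$ takes values in $T_2$.

As a graded $H$-module, $T_2=k[v,y_1^q,y_2^q]\otimes M$, where
$$M=k[\Phi_1,\Phi_2,y_1,y_2]/(y_1^q,y_2^q).$$
Taking coefficients, we may assume that $c$ takes values in $M$ and has degree $-jw-iq$ for some $i\ge0$.

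The action preserves total degree in $(\tau,y_1,y_2)$. So we may also assume that $c$ is homogeneous of some degree $\kappa$ in these three variables. Suppose $c\neq0$. Since $\deg\tau\equiv1 \pmod q$, we have $\kappa\equiv j\pmod q$. Since $\tau^{j+1}$ divides $c$, we have $\kappa>j$. Hence $\kappa\ge q$.

For $a=1,2$ put $t_a=y_a/\Phi_a$. Then $t_a^q=0$ and $\tau\cdot t_a=t_a+\tau$. The cocycle identity shows that $c$ is the coboundary of
$$f_a=-c(-t_a)\in M[\Phi_a^{-1}].$$
The element $f_a$ has degree $-jw-iq\le0$, and it has degree $\kappa$ in $(y_1,y_2)$.

Put $\eta=\Phi_1y_2-\Phi_2y_1$, which is invariant. We have
$$M[\Phi_1^{-1},\Phi_2^{-1}]=k[\Phi_1^{\pm1},\Phi_2^{\pm1}][t_1,\eta]/(t_1^q,\eta^q).$$
So the invariants of this ring are spanned over $k[\Phi_1^{\pm1},\Phi_2^{\pm1}]$ by $1,\eta,\dots,\eta^{q-1}$. The invariant $f_1-f_2$ has degree $\kappa\geq q$ in $(y_1,y_2)$, so it is zero.

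Since $M$ is free over $k[\Phi_1,\Phi_2]$, it follows that $f_1=f_2\in M$. An element of $M$ of degree $\le0$ and of positive degree in $(y_1,y_2)$ is zero. So $c=0$, a contradiction. ∎

## 6. Proof of Theorem B

Put $\tilde R=S\otimes Y$ and $R=\tilde R^G=S^G\otimes Y$.

**Proposition 5.** *The functor $\rho\mapsto c_\rho$, where $c_\rho(\tau)=\rho\big(\gamma(\tau)\gamma(0)^{-1}\big)$, is an equivalence $\operatorname{Rep}G\to\mathcal C(R)$. It is compatible with tensor products and forgetful functors.*

**Proof.** The compatibilities are clear from the formula.

*Additive cocycles.* We first show that every additive cocycle of degree $0$ in $\tilde R$ is the coboundary of an element of $S_0$. As an $H$-module, $\tilde R=S\oplus(S\otimes Y^+)$. Lemma 3 treats the first summand.

Suppose there is a nonzero additive cocycle of degree $0$ in the second summand. Take its component of lowest degree $jw$ in $S$. The $D_l$ with $l>0$ raise degrees in $S$. So this component is a cocycle in $S_{jw}\otimes Y^+$ for the action on $Y^+$ alone. Its coordinates in a basis of $S_{jw}$ have degree $-jw$, and they vanish by Lemma 4. This is a contradiction.

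*Matrix cocycles.* Give $\tilde R[\tau]$ a second grading, called *order*, by
$$\operatorname{ord}a_{j,l}=\operatorname{ord}z=1,\qquad\operatorname{ord}y_i=q^{N-i},\qquad\operatorname{ord}\tau=0.$$
The $H$-action preserves order. Let $c$ be a cocycle of rank $r$ over $\tilde R$. Its part of order $0$ has entries of degree $0$ in $k[\tau]$, so this part is $1$.

If $c\ne1$, let $c'$ be the part of $c-1$ of lowest order $i>0$. The entries of $c'$ are additive cocycles of degree $0$. So $c'=\tau\cdot f-f$ for a matrix $f$ over $S_0$ of order $i$. The matrix $1+f$ is invertible, and the cocycle
$$(\tau\cdot(1+f))^{-1}\,c\,(1+f)$$
agrees with $1$ in orders at most $i$.

The degree $0$ part of $\tilde R[\tau]$ is finite-dimensional, so repeating this step terminates. We obtain a morphism of schemes $\rho:G\to\mathrm{GL}_r$ with $\rho(1)=1$ and
$$c(\tau)=\rho(\gamma(\tau))\,\rho(\gamma(0))^{-1}. \tag{8}$$

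*Essential surjectivity.* Suppose $c$ has coefficients in $R$. Let $g\in G(K)$ for a $k$-algebra $K$. Then (8) is unchanged when $\gamma$ is replaced by $\gamma g$. This says that the entries of
$$x\mapsto\rho(x)^{-1}\rho(xg)$$
are $H$-invariant elements of $S_0\otimes K$. By Lemma 3 they lie in $K$. Evaluating at $x=1$ gives $\rho(xg)=\rho(x)\rho(g)$. So $\rho$ is a representation and $c=c_\rho$.

*Full faithfulness.* If $Ac_\rho=c_{\rho'}A$, then $x\mapsto\rho'(x)^{-1}A\rho(x)$ is $H$-invariant. By Lemma 3 it is constant, equal to $A$. So $A$ is a morphism of representations. The converse is clear. ∎

It remains to apply Proposition 1 to the polynomial ring $R$, which has $s=\nu+N+1$ variables.

Let $B\subset\operatorname{Spec}R$ be the locus where the vectors $y$ and $\phi$ are linearly dependent. It is closed and $\mathbf G_m$-stable. Outside $B$ we have $y\ne0$, which gives (i). The components of $D_1$ and of the Euler field along the $\partial/\partial y_i$ are $\phi$ and $y$, which gives (ii).

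At a point of $B$, either $y=0$ or $\phi=\lambda y$ for a scalar $\lambda$. The first locus has dimension $\nu+1$. On the second, the equations
$$y_{i+1}^q=\lambda y_i\quad(i<N),\qquad z=\lambda y_N$$
show that $\lambda$ and $y_1$ determine $y_2,\dots,y_N,z$. So $\dim B\le b:=\nu+2$.

We may take $e=q!\,w$. Then $b$ and $\delta=2qe$ do not depend on $N$, and
$$n=s-1-b=N-2,\qquad \iota\ge N-b\delta-(q-1)^2 .$$
Thus Proposition 1 applies for every sufficiently large $n$. It gives a Fano $n$-fold $X$ with no free rational curve. By Propositions 1(b) and 5,
$$\operatorname{Rep}\pi_1^N(X)\simeq\mathcal C(R)\simeq\operatorname{Rep}G,$$
compatibly with tensor products and fibre functors. Tannaka duality gives $\pi_1^N(X)\cong G$. The formulas for $\operatorname{Pic}X$ and $H^1(X,\mathcal O_X)$ follow from Proposition 1(c). ∎
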